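# Approximability of the Potts Model on Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a fully polynomial randomized approximation scheme (FPRAS) for the ferromagnetic $q$-state Potts model on planar graphs, for every integer $q\ge2$ and arbitrary edge interactions. The algorithm also works for the random-cluster model at every rational $q\ge4$. It therefore approximates the Tutte polynomial $T(G;x,y)$ of a planar graph whenever $x,y>1$ and $(x-1)(y-1)\ge4$. For $q>4$ this is a six-vertex model in the antiferroelectric regime, and it has a first-order phase transition. On general graphs the same problem is #BIS-hard.

## 1 Introduction

The Potts model assigns one of $q$ colours to each vertex of a graph $G=(V,E)$. An edge $e$ with equal colours at its ends contributes a factor $1+v_e$, and the model is *ferromagnetic* if every $v_e>0$. Fortuin and Kasteleyn [FK72] wrote the partition function as
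$$Z(G;q,v)=\sum_{A\subseteq E}q^{k(A)}\prod_{e\in A}v_e ,$$
where $k(A)$ is the number of components of $(V,A)$. This sum makes sense for all real $q>0$ and defines the *random-cluster model*. For $q=(x-1)(y-1)$ and $v_e=y-1$, it equals the Tutte polynomial $T(G;x,y)$ up to an explicit factor.

On planar graphs the model is tied to the six-vertex model. For $q\ge4$, Baxter, Kelland and Wu [BKW76] express $Z(G;q,v)$ as a six-vertex partition function on the medial graph, with positive weights and anisotropy $\Delta=-\sqrt q/2$. At $q=4$ the weights lie on the line $c=a+b$ that separates the disordered phase from the antiferroelectric phase. For $q>4$ they are antiferroelectric, and they lose arrow reversal symmetry. In that range the Potts transition on the square lattice is of first order [DGHMT21], and the usual Markov chains mix exponentially slowly on the critical torus [GL18].

Exact evaluation on planar graphs is #P-hard, except for $q=1$, $q=2$ and finitely many special points [Ver05]. Welsh [Wel93] conjectured that an FPRAS exists throughout the quadrant $x,y\ge1$. One is known on all graphs for $q=2$ [JS93] and for $q\le1$ [ALOV19], and on dense graphs for general $q$ [AFW95]. For $q>2$, however, Goldberg and Jerrum [GJ12a] proved that approximation on general graphs is as hard as #BIS, the problem of counting independent sets in bipartite graphs. Their study of planar graphs [GJ12b] left the ferromagnetic quadrant open.

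Cai, Liu and Lu [CLL19] began the classification of the six-vertex model by approximation complexity. They asked about the planar case, and in particular about $T(G;3,3)$, where $q=4$. Chen and Liu [CL26] recently gave an FPRAS for the closed disordered phase, which covers planar graphs at $q=4$. Their method rests on a log-concavity property that fails for the antiferroelectric weights. For $q>4$, polynomial-time algorithms at all temperatures were known for special families, such as lattice tori with $q$ very large [BCHPT20]. The best bound we know for all planar graphs is the $\exp(\widetilde O(|E|^{1/3}))$ algorithm of Liu and Yin [LY26], which does not use planarity.

**Theorem 1.1.** *Fix a rational $q$ with $q\ge4$ or $q\in\{2,3\}$. There is an FPRAS for $Z(G;q,v)$ on planar graphs $G$ with positive rational edge weights $v$ given in binary.*

**Corollary 1.2.** *The ferromagnetic Potts model has an FPRAS on planar graphs for every integer $q\ge2$. So does $T(G;x,y)$, for all rationals $x,y>1$ with $(x-1)(y-1)\ge4$ or $(x-1)(y-1)=3$.*

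Thus on planar graphs the first-order transition is not a computational barrier, although the #BIS-hardness proof for general graphs is built on exactly such a transition.

Our algorithm sweeps across the graph one edge at a time. At each stage it keeps polynomially many boundary conditions, essentially those that are wired on one arc and free on the rest. Section 3 proves two structural theorems about them. The first lets two samples trade boundary conditions while the change stays confined behind a single loop. The second says that a piece of a loop is most likely under the boundary condition that joins its two ends directly, whatever lies outside. Section 4 combines these into a variance inequality for two copies of the model. Section 5 turns the inequality into an FPRAS.

Several tools are borrowed.

- The passage from a two-copy inequality to a sampler is OpenAI's replication argument for perfect matchings [OAI26]; see also [LM26]. We include its proof.
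- Learning the weights of auxiliary states during annealing is due to Jerrum, Sinclair and Vigoda [JSV04].
- Our heights are those of the restricted solid-on-solid models [ABF84, Pas87].
- Exchanging disagreement clusters goes back to [vdB93, She05].

## 2 Preliminaries

Throughout, $q$ is fixed and $\lambda=\sqrt q$. Constants may depend on $q$.

### 2.1 The random-cluster model as a loop circuit

A *circuit* has an even number $N\ge4$ of vertical wires, joined at the bottom in pairs $(1,2),(3,4),\dots$. *Column $i$* is the space between wires $i$ and $i+1$, with indices modulo $N$. Odd columns are black and even columns are white. We write $\bar c$ for the colour opposite to $c$.

Gates $1,\dots,T$ are placed from bottom to top. Gate $s$ lies in a column $i_s<N$ and has a weight $x_s\in(0,1]$. In state $0$ it lets its two wires pass. In state $1$ it cuts them, joins the two lower ends by a *lower turn*, and joins the two upper ends by an *upper turn*.

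Let $D_t$ be a disc containing the bottom and the first $t$ gates. Its boundary meets the wires in $N$ points. A *pattern* $\tau$ is a noncrossing perfect matching of these points, drawn by chords outside $D_t$ on the sphere. The chord joining $i$ to $i+1$ is the *short chord over column $i$*.

A *state* is a triple $z=(t,\tau,X)$ with $X\in\{0,1\}^t$, and $t$ is its *time*. Its picture consists of $\ell(z)$ disjoint loops, which cut the sphere into black and white *regions*. Put
$$w(z)=\lambda^{\ell(z)}\prod_{s:X_s=1}x_s,\qquad Z_{t,\tau}=\sum_Xw(t,\tau,X),\qquad \pi_{t,\tau}=w/Z_{t,\tau}.$$
The Appendix gives the standard reduction from Theorem 1.1 to approximating $Z_{T,\tau_0}$, where $\tau_0=\{(1,2),(3,4),\dots\}$.

For $t\ge1$, moving gate $t$ from the disc into the pattern gives a state $z^\downarrow$ at time $t-1$. We call this *deletion*. The picture does not change, except that a loop formed by the upper turn and a short chord is discarded. If $z\sim\pi_{t,\tau}$, then given $X_t$ the state $z^\downarrow$ has law $\pi_{t-1,\tau'}$, where $\tau'$ is its pattern.

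Regard the gates as vertices of degree four, and call the resulting faces *cells*. In each of its states, a gate *joins* its two cells of one colour. Give each black cell $u$ a basis vector $e_u$. Let $r(X,\tau)$ be the dimension of the span of the vectors $e_u-e_{u'}$, over the pairs of black cells joined by a gate or by $\tau$. Switching a gate so that it joins black cells lowers $\ell$ by one if this merges two regions, and raises $\ell$ by one otherwise. Hence
$$\ell(t,\tau,X)=\#\{\text{gates joining black cells}\}-2\,r(X,\tau)+C_{t,\tau},\tag{1}$$
where $C_{t,\tau}$ does not depend on $X$. The same holds with the colours exchanged.

### 2.2 Boundary patterns and walls

The *pure pattern* of colour $c$ consists of the short chords over all $\bar c$-columns. It joins all $c$-columns through an outer region, the *hub*.

Let $J$ be a proper subset of the $c$-columns. Outside $D_t$, insert a gate of weight one, called a *spoke*, in each $c$-column, and close the picture with the pure pattern. Put the spokes in $J$ in state $1$ (*closed*) and the others in state $0$ (*open*). This creates no loop outside $D_t$, and defines a pattern $\delta(c,J)$. Thus $\delta(c,\emptyset)$ is the pure pattern. If $J$ contains all $c$-columns but one, then $\delta(c,J)=\delta(\bar c,\emptyset)$.

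An *interval* is a proper, possibly empty, set of cyclically consecutive $c$-columns. Two boundary points $x,y$ of opposite parity cut the circle into a *black arc* and a *white arc*, named by the colour of their end columns. Let $J^c$ be the interval of $c$-columns in the $\bar c$-arc. The *Dobrushin pattern*
$$\delta_{xy}=\delta(\text{black},J^{\text{black}})=\delta(\text{white},J^{\text{white}})$$
consists of the chord $xy$ and short chords. Every $\delta(c,J)$ with $J$ an interval has this form.

In a state with pattern $\delta_{xy}$, take the loop through the chord $xy$ and remove that chord. What remains is the *wall*, a path of *type* $(t,x,y)$. It may use short chords, and it determines the states of the gates it visits. Its *$c$-side* is the side on which the adjacent region has colour $c$.

Loop counts add over the two sides of a loop. So, given a loop, the unvisited gates on its two sides are independent, and their law on each side depends only on that side.

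### 2.3 Approximation algorithms and two tools

An FPRAS for $Z$ outputs a number within a factor $1\pm\varepsilon$ of $Z$ with probability at least $3/4$, in time polynomial in the input length and $1/\varepsilon$.

The Dirichlet form of a reversible kernel $P$ with stationary law $\mu$ is
$$\mathcal E(F)=\tfrac12\sum_{z,z'}\mu(z)P(z,z')\,(F(z)-F(z'))^2 .$$
If $\operatorname{Var}_\mu F\le C\,\mathcal E(F)$ for all $F$, then the lazy chain started at $z$ is within total variation distance $\zeta$ of $\mu$ after $O(C\log(1/(\zeta\mu(z))))$ steps.

We also use the four functions theorem [AD78]. If nonnegative functions on a finite distributive lattice satisfy $f_1(X)f_2(Y)\le f_3(X\vee Y)f_4(X\wedge Y)$ for all $X,Y$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$.

Rank is submodular and $\lambda\ge1$. So by (1), $w$ is log-supermodular in the set of gates and spokes that join $c$-cells. For disjoint $J_1,J_2$ with proper union, the four functions theorem gives
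$$Z_{t,\delta(c,J_1)}\,Z_{t,\delta(c,J_2)}\le Z_{t,\delta(c,J_1\cup J_2)}\,Z_{t,\delta(c,\emptyset)}.\tag{2}$$

## 3 Confinement and Domination Theorems

Draw a state with pattern $\delta(c,J)$ using its spokes. The *sea* is the region containing the hub. A *$c$-island* is a loop bounding the sea together with everything behind it, including the states of the gates and spokes there. If $J$ is an interval, all closed spokes lie in one island.

**Theorem 3.1 (confinement).** *Let $\emptyset\ne K\subseteq J$. There is a Markov kernel on pairs of states at time $t$ that is reversible for $w\otimes w$ and can be simulated in polynomial time. It either leaves the pair unchanged, or moves it between the two pairs of patterns*
$$\big(\delta(c,J),\,\delta(c,\emptyset)\big)\quad\text{and}\quad\big(\delta(c,J\setminus K),\,\delta(c,K)\big).$$
*If $K=J$, a pair with either of these pairs of patterns always moves.*

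*Suppose that $(z,u)$ has the first pair of patterns, and that the closed spokes of some island $\Lambda$ of $z$ are exactly $K$. Then:*

1. *the pair moves, to $(z',u')$ say, with probability one;*
2. *every island of $z$ other than $\Lambda$ is an island of $z'$;*
3. *the joint law of $u'$ and the remaining, "new", islands of $z'$ depends only on $t$, $\Lambda$ and $u$.*

**Theorem 3.2 (domination).** *Let $a$ be a wall of type $(t,x,y)$, and let $\tau$ be any pattern containing the short chords used by $a$. Let $E_a$ be the event that the gates visited by $a$ have the states that $a$ prescribes. Then $\pi_{t,\tau}(E_a)\le\pi_{t,\delta_{xy}}(E_a)$.*

The proof of Theorem 3.1 uses a description of the loops by heights. Define
$$\psi(-1)=0,\qquad\psi(0)=1,\qquad\psi(k+1)=\lambda\psi(k)-\psi(k-1).$$
For $q\ge4$, $\psi(k)>0$ for all $k\ge0$. For $q=2$ the sequence starts $1,\sqrt2,1,0$, and for $q=3$ it starts $1,\sqrt3,2,\sqrt3,1,0$. The *allowed heights* are the integers $k\ge0$ before the first zero, if there is one. This is the only place where we restrict $q$ beyond $q\ge1$.

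Call the gates and the spokes *sites*. They are the vertices of a connected 4-regular graph on the sphere, so its cells are discs. A *height function* $h$ assigns an allowed height to every cell and every site, subject to three rules:

- $c$-cells have even height and $\bar c$-cells have odd height;
- the hub has height $0$;
- the height of a site differs by at most one from that of each incident cell.

A site of even height joins its $c$-cells, and a site of odd height joins its $\bar c$-cells. So $h$ determines the states of all gates and spokes. Open spokes have height $0$ and closed spokes have height $1$. Give $h$ the weight
$$\prod_{\text{cells }u}\psi(h(u))\ \prod_{\text{sites }s}\psi(h(s))^{-1}\prod_{\text{gates }s:\,X_s=1}x_s .\tag{3}$$

**Lemma 3.3.** *Fix $J$. The height functions inducing a state $z$ with closed spokes $J$ have total weight $w(z)$. Given $z$, the heights of the regions form a Markov chain on the tree of regions. It starts from $0$ at the sea and steps from $k$ to $k\pm1$ with probability $\psi(k\pm1)/(\lambda\psi(k))$.*

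*Proof.* The height functions inducing $z$ are exactly those that are constant on each region, vanish on the sea, and change by one across each loop. A region with $d$ boundary loops has Euler characteristic $2-d$. This equals its number of cells minus its number of sites. Hence the $\psi$-factors in (3) multiply to
$$\prod_{R\ne\text{sea}}\frac{\psi(h(R))}{\psi(h(\text{parent of }R))}.$$
Now sum from the leaves of the tree, using $\psi(k-1)+\psi(k+1)=\lambda\psi(k)$. ∎

*Proof of Theorem 3.1.* Given a pair with one of the two pairs of patterns, sample height functions $h,h'$ by Lemma 3.3. Consider the set where $h\ne h'$ in the incidence graph of sites and cells. Let $S$ be the union of its components that contain a spoke of $K$. If $S$ contains a spoke of $J\setminus K$, do nothing. Otherwise exchange $h$ and $h'$ on $S$, and then forget the heights.

The two functions agree on the outer boundary of $S$, so the results are height functions. The exchange preserves $S$ and the product of the weights (3). It is therefore a weight-preserving involution, and the kernel is reversible. If $K=J$, the exchange is never blocked.

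The difference $h-h'$ is even on cells, and it changes by at most two between a cell and an incident site. So it cannot be positive at one of them and negative at the other. It thus has constant sign on each component.

Now let $(z,u)$ and $\Lambda$ be as in the statement. On the spokes of $K$ we have $h=1$ and $h'=0$, so $h>h'\ge0$ throughout $S$. Since $h=0$ on the sea, $S$ avoids the sea. A site and an incident cell lie in the same region or in adjacent regions, so a connected set that avoids the sea stays in one island. Hence $S\subseteq\Lambda$, which proves part 1.

The exchange changes no site of the sea or of another island, which proves part 2. Finally, $S$, $u'$ and the new islands are determined by $\Lambda$, the restriction of $h$ to $\Lambda$, and $h'$. By Lemma 3.3 the law of that restriction depends only on $\Lambda$. This proves part 3. ∎

*Proof of Theorem 3.2.* Enlarge the disc to contain the short chords used by $a$. Then $a$ cuts the disc into its black and white sides. The pattern $\delta=\delta_{xy}$ joins all black boundary cells on the black side, and joins no other black cells.

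Assign each gate to the side containing its centre. A visited gate on the $c$-side joins its $c$-cells when $a$ is present. For a configuration $X$, let $X_b$ and $X_w$ be the sets of gates that join *black* cells and lie on the black side and the white side, respectively. Order configurations so that
$$X\vee Y=(X_b\cup Y_b,\ X_w\cap Y_w),\qquad X\wedge Y=(X_b\cap Y_b,\ X_w\cup Y_w).$$
If $X\in E_a$, then $X\vee Y\in E_a$. By (1) and the four functions theorem, it suffices to prove that, for $X\in E_a$ and all $Y$,
$$r(X,\tau)+r(Y,\delta)\ \ge\ r(X\vee Y,\delta)+r(X\wedge Y,\tau).\tag{4}$$

Write $\langle\cdot\rangle$ for the span of the vectors belonging to the listed gates and patterns. Let $I$ be the space of zero-sum vectors supported on the black cells of the black side. Set
$$\iota=\langle X_b\cap Y_b\rangle,\qquad \kappa=\langle X_w\cap Y_w\rangle,\qquad \alpha=\langle X_b\rangle,\qquad\beta=\langle Y_b,\delta\rangle,$$
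$$\gamma=\langle X_w,\tau\rangle+\iota,\qquad\rho=\langle Y_w\rangle+\iota .$$
Then $\alpha,\beta\subseteq I$ and $\iota\subseteq\alpha\cap\beta$. We need three further facts.

- **$\gamma\cap I\subseteq\beta$.** The gates of $X_w$ are not visited by $a$, so their cells are on the white side. A vector of $\langle X_w,\tau\rangle\cap I$ is thus supported on boundary cells of the black side, and $\delta$ joins all of these.
- **$\rho\cap I\subseteq\alpha$.** If a gate of the white side has a black cell on the black side, that cell borders $a$. The black cells bordering $a$ are connected by gates of $X_b$.
- **$\kappa\subseteq\gamma\cap\rho$ and $\kappa\cap I=0$.** The second statement holds because $\kappa$ is supported on the white side.

By the first two facts, $\alpha\cap\gamma$ and $\beta\cap\rho$ are subspaces of $\alpha\cap\beta$. Their intersection lies in $\gamma\cap\rho\cap I$. Using the third fact,
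$$\dim(\alpha\cap\gamma)+\dim(\beta\cap\rho)\le\dim(\alpha\cap\beta)+\dim(\gamma\cap\rho)-\dim\kappa .$$
Subtract this from $\dim\alpha+\dim\beta+\dim\gamma+\dim\rho$ to obtain
$$\dim(\alpha+\gamma)+\dim(\beta+\rho)\ \ge\ \big(\dim(\alpha+\beta)+\dim\kappa\big)+\dim(\gamma+\rho).$$
This is (4). ∎

## 4 A Two-Copy Inequality

### 4.1 The Markov chain

Call $J$ *admissible* if it is an interval, or an interval with one column removed. A *sector* is a pair $\sigma=(t,\delta(c,J))$ with $0\le t\le T$ and $J$ admissible. The set $\mathcal S$ of sectors has size $O(TN^3)$. Let $\Omega$ be the set of states in these sectors.

Suppose we have numbers $\hat Z_\sigma$ within a factor $B=6$ of $Z_\sigma$. We call such numbers *accurate*. Define a distribution on $\Omega$ by $\Pi(z)\propto w(z)/\hat Z_\sigma$ for $z$ in sector $\sigma$. Every sector has mass at least $1/(B^2|\mathcal S|)$.

The *pair chain* on $\Omega\times\Omega$ chooses uniformly from the following polynomially long list of moves.

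1. A move is indexed by a sector $(t,\tau)$ with $t\ge1$ and a bit $b$ for which deletion leads to a sector. If the first state lies in $(t,\tau)$ and has $X_t=b$, propose its deletion. If it is the deletion of such a state, propose that state.
2. A move is indexed by two sectors with the same time. If the first state lies in one of them, propose the same gate states in the other.
3. A move is indexed by $(t,c,J,K)$, with $J$, $K$ and $J\setminus K$ admissible. Propose a step of the kernel of Theorem 3.1.

A move that does not apply does nothing. Proposals are accepted by the Metropolis rule for $\Pi\otimes\Pi$. For a move of the third kind, the Metropolis ratio is the product of the two old values of $\hat Z$ divided by the product of the two new values.

Let $\mathcal E$ be the Dirichlet form of this chain. Write $(f\oplus g)(z,u)=f(z)+g(u)$.

**Theorem 4.1.** *There is a fixed polynomial $C=C(N,T)$ such that $\operatorname{Var}_\Pi f\le C\,\mathcal E(f\oplus g)$ for all $f,g:\Omega\to\mathbb R$.*

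Fix $f$ and $g$ for the rest of this section. Let $\eta$ be the largest $L^2$ norm among the following increments.

- **(a)** $f(z)-f(z^\downarrow)$ for $z\sim\pi_\sigma$, on the event $z^\downarrow\in\Omega$.
- **(b)** The change of $f(z)$ for $z\sim\pi_\sigma$ when one spoke is switched, both sets of closed spokes being admissible.
- **(c)** $f(z)+g(u)-f(z')-g(u')$ for a proposal of the third kind, with $z\sim\pi_{t,\delta(c,J)}$ and $u\sim\pi_{t,\delta(c,\emptyset)}$ independent.

These proposals are accepted with probability at least $B^{-2}$, $B^{-2}\lambda^{-2}$ and $B^{-4}$, respectively. The first bound holds because deletion does not decrease the probability of a state within its sector. The second holds because a switch changes $\ell$ by one. The third follows from (2). Hence
$$\eta^2\le\operatorname{poly}(N,T)\,\mathcal E(f\oplus g).\tag{5}$$

For random variables, write $A\approx A'$ if $\|A-A'\|_2\le\operatorname{poly}(N,T)\,\eta$. A relation "on an event" means that the difference is multiplied by the indicator of the event. Such relations survive conditional expectation, and passage to a measure that is at most a constant times the original one. We may also add polynomially many of them. We never derive them by induction, so the polynomial factors do not compound.

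Let $f_*$ be the value of $f$ on the unique state of the sector $(0,\delta(\text{black},\emptyset))$. We will show that $f\approx f_*$ in every sector.

### 4.2 Erasing a state

We assign to each $c$-island $\Lambda$ at time $t$ a number $p_t^c(\Lambda)$, its *content*.

First consider how deletion acts on an island with no closed spokes, in a state with the pure pattern.

- If gate $t$ is in state $0$, or if the island does not meet it, the island is unchanged.
- If the gate is in state $1$ in a $\bar c$-column, the small loop through its upper turn vanishes. Its lower turn becomes a short chord.
- If the gate is in state $1$ in a $c$-column, it becomes a closed spoke of the island containing it.

In each case the resulting island $\Lambda^\downarrow$ depends only on $\Lambda$. Contents are now defined by three rules.

- If $\Lambda$ has no closed spokes and $t=0$, then $p^c_0(\Lambda)=0$.
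- If $\Lambda$ has no closed spokes and $t\ge1$, then $p^c_t(\Lambda)=p^c_{t-1}(\Lambda^\downarrow)$. If $\Lambda$ vanishes, its content is $0$.
- If the closed spokes of $\Lambda$ form a nonempty interval $K$, draw $u\sim\pi_{t,\delta(c,\emptyset)}$, apply Theorem 3.1, and set
$$p^c_t(\Lambda)=\mathbb E\Big[g(u')-g(u)+\sum_{\text{new islands }\Lambda'}p^c_t(\Lambda')\Big].\tag{6}$$

The new islands have no closed spokes, so the recursion terminates. By Theorem 3.1(3), the right side of (6) depends only on $t$ and $\Lambda$. Let $F^c(z)$ be the total content of the $c$-islands of $z$.

**Lemma 4.2.** *If $J$ is an interval and $z\sim\pi_{t,\delta(c,J)}$, then $f(z)\approx f_*+F^c(z)$.*

*Proof.* Erase $z$ by repeating two operations.

- If some spokes are closed, apply Theorem 3.1 with $K=J$ and a fresh $u\sim\pi_{t,\delta(c,\emptyset)}$. By reversibility, $z'$ then has law exactly $\pi_{t,\delta(c,\emptyset)}$.
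- If no spoke is closed and $t\ge1$, delete the top gate. Given the state of that gate, the result has the law of its sector, and it has at most one closed spoke.

After at most $2t+1$ operations we reach the state of the sector $(0,\delta(c,\emptyset))$. Closing spokes one at a time at time $0$ shows, by (b), that its $f$-value is within $N\eta$ of $f_*$. Adding the increments (a) and (c) along the way gives
$$f(z)\approx f_*+\sum_{\text{exchanges}}\big(g(u')-g(u)\big).$$
By Theorem 3.1 and the definition of contents, the conditional expectation of the last sum given $z$ is $F^c(z)$. ∎

### 4.3 The value of a wall

Let $U\sim\pi_{t,\delta_{xy}}$ have wall $a$. For either colour $c$, the $\bar c$-side of the wall is a $c$-island, which we call the *main* $c$-island. Let $A^c$ be its content. Let $B^c$ be the total content of the other $c$-islands, all of which lie on the $c$-side. Put
$$\xi^c=A^c-B^{\bar c},\qquad\varphi^c(a)=\mathbb E[\xi^c\mid a],\qquad\varphi=\varphi^{\text{black}}.$$
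Note that $\xi^c$ depends only on $a$ and its $\bar c$-side.

Every wall has at most two *successors*, which are again walls.

**Splitting.** Suppose $a$ uses a short chord. Take the first one, lying over a column $i$ of colour $c$, and write $J^c=J_1\cup\{i\}\cup J_2$ with $J_1$ and $J_2$ on the two sides of $i$. Opening spoke $i$ splits the main $c$-island into islands $\Lambda_1,\Lambda_2$ with closed spokes $J_1,J_2$. Removing the short chord splits $a$ into paths $a_1,a_2$. These are the successors: $a_j$ is a wall for the pattern $\delta(c,J_j)$, with main $c$-island $\Lambda_j$.

**Stopping.** Suppose $a$ is the upper turn of gate $t$, or that $t=0$ and $a$ is a single bottom join. Then $a$ has no successor.

**Descending.** Otherwise $t\ge1$ and $a$ uses no short chord. Its successor is the same path $a^\downarrow$, of type $(t-1,x,y)$.

One case of descending needs a check. If $a$ uses the lower turn of gate $t$, that turn becomes a short chord of $a^\downarrow$, and this chord must belong to $\delta_{xy}$. Let $c$ be the colour of the region between the two turns. That region borders $a$, so the upper turn ends in the $c$-arc. Column $i_t$ has colour $\bar c$, so $\delta_{xy}$ does have a short chord over it.

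**Lemma 4.3.** *For $U\sim\pi_{t,\delta_{xy}}$ with wall $a$:*

1. *$\xi^c\approx\varphi(a)$ and $\varphi^c(a)\approx\varphi(a)$ for both colours $c$;*
2. *$\varphi(a)\approx\sum_{a'}\varphi(a')$, where the sum is over the successors of $a$.*

*Proof.* Lemma 4.2, applied to both colours, gives $A^c+B^c\approx A^{\bar c}+B^{\bar c}$. That is, $\xi^c\approx\xi^{\bar c}$. These two variables are independent given $a$, so
$$\|\xi^c-\xi^{\bar c}\|_2^2=\|\xi^c-\varphi^c\|_2^2+\|\xi^{\bar c}-\varphi^{\bar c}\|_2^2+\|\varphi^c-\varphi^{\bar c}\|_2^2 .$$
This proves part 1. We prove part 2 separately on each of the three events.

*Stopping.* One side of the wall is a single cell, of colour $\bar c$ say. Then $A^c=B^{\bar c}=0$, so $\varphi(a)\approx\xi^c=0$.

*Descending.* Let $H$ be the event that $a$ visits gate $t$ or that gate $t$ is in state $0$. Switching an unvisited gate from $1$ to $0$ preserves $a$ and divides the weight by at most $\lambda$. Hence $\Pr(H\mid a)\ge1/(1+\lambda)$.

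On $H$, the state $U^\downarrow$ has pattern $\delta_{xy}$ and wall $a^\downarrow$, and its law is at most $\pi_{t-1,\delta_{xy}}$. The islands other than the main ones have no closed spokes, so deletion changes neither $B^{\text{black}}$ nor $B^{\text{white}}$. By Lemma 4.2 and (a),
$$\xi^c(U)-\xi^c(U^\downarrow)=F^c(U)-F^c(U^\downarrow)\approx f(U)-f(U^\downarrow)\approx0\quad\text{on }H.$$
Part 1, at times $t$ and $t-1$, now gives $\varphi(a)\approx\varphi(a^\downarrow)$ on $H$. This difference is a function of $a$, so we may drop the restriction to $H$.

*Splitting.* Fix $i$, and work on the event that $a$ splits at column $i$. Let $U^\circ$ be $U$ with spoke $i$ opened. Its law is at most $\lambda^2\pi_{t,\delta(c,J_1\cup J_2)}$.

Draw $u\sim\pi_{t,\delta(c,\emptyset)}$ and apply Theorem 3.1 to $(U^\circ,u)$ with $K=J_2$, obtaining $(U',u')$. If $J_2=\emptyset$, put $(U',u')=(U^\circ,u)$ instead. The state $U'$ has pattern $\delta(c,J_1)$. By reversibility and (2), its law is at most $\lambda^2\pi_{t,\delta(c,J_1)}$. So (b), (c) and Lemma 4.2 give
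$$f(U)\approx f(U^\circ)\approx f(U')+g(u')-g(u)\approx f_*+F^c(U')+g(u')-g(u).$$
By Theorem 3.1 and (6), the conditional expectation of the right side given $U$ is
$$f_*+p^c_t(\Lambda_1)+p^c_t(\Lambda_2)+B^c .$$
Lemma 4.2 also gives $f(U)\approx f_*+A^c+B^c$. Hence $A^c\approx p^c_t(\Lambda_1)+p^c_t(\Lambda_2)$.

The $\bar c$-islands counted by $B^{\bar c}$ are those inside $\Lambda_1$ together with those inside $\Lambda_2$. Given $a$, the interior of $\Lambda_j$ has the law used to define $\varphi^c(a_j)$. Subtracting $B^{\bar c}$ and conditioning on $a$ therefore gives
$$\varphi^c(a)\approx\varphi^c(a_1)+\varphi^c(a_2).$$
By Theorem 3.2, the law of $a_j$ is at most the law of the wall of its own type. So part 1 lets us replace $\varphi^c$ by $\varphi$ in all three terms. Finally, sum over $i$. ∎

### 4.4 Proof of Theorem 4.1

Let $z\sim\pi_{t_0,\delta_{x_0y_0}}$. Root its tree of regions at the black sea. For a loop $L$, let $c(L)$ be the colour of the adjacent region on the root side.

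The loop $L$, with everything behind it, is a possible $c(L)$-island. For the loop through $x_0y_0$ it is the main black island. Any other loop becomes an island without closed spokes if we use the pure pattern of colour $c(L)$ and let all gates on its root side join $c(L)$-cells. Let $P(L)$ be the content of this island. Telescoping over the tree gives
$$F^{\text{black}}(z)=\sum_L\Big(P(L)-\sum_{L'\text{ child of }L}P(L')\Big).\tag{7}$$

We turn each loop $L$ into a wall $a_L$.

- If $L$ contains the chord $x_0y_0$, remove that chord.
- If $L$ does not contain $x_0y_0$ but uses a short chord, remove the first one.
- Otherwise let $s$ be the last gate that $L$ visits. The loop uses only the lower turn of that gate. Removing the turn leaves a wall of type $(s-1,i_s,i_s+1)$.

In the last case, deleting gates $t_0,\dots,s$ changes neither $P(L)$ nor the contents of the children of $L$. So in all three cases, the summand in (7) equals $\xi^{c(L)}$, evaluated on $a_L$ and the actual configuration behind $L$.

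Call the walls $a_L$ and all their iterated successors the *pieces* of $z$. A piece of type $(t,x,y)$ is the part of a loop of $z$ that starts downward from $x$ at time $t$ and ends at $y$. Hence each of the at most $(T+1)N^2$ types occurs at most once.

Fix a wall $a$ of type $(t,x,y)$, and condition on the gates after $t$. The first $t$ gates then have law $\pi_{t,\tau}$ for some pattern $\tau$. If $a$ is a piece, then $E_a$ holds and $\tau$ contains the short chords used by $a$. Theorem 3.2 gives
$$\Pr(a\text{ is a piece of }z)\le\pi_{t,\delta_{xy}}(\text{the wall is }a).\tag{8}$$

Given that a particular loop $L$ is present, the configuration behind it has the same law as the corresponding side of $a_L$ under the Dobrushin measure of its type. By (8), we can apply Lemma 4.3(1) to each type and add the results. This gives
$$F^{\text{black}}(z)\approx\sum_L\varphi(a_L).$$
Along successors, either the time decreases, or the time is unchanged and the number of short chords decreases. So the process terminates, and we have the exact identity
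$$\sum_L\varphi(a_L)=\sum_{\text{pieces }a}\Big(\varphi(a)-\sum_{a'\text{ successor of }a}\varphi(a')\Big).$$
By (8) and Lemma 4.3(2), the term of each type is $\approx0$. Thus $F^{\text{black}}(z)\approx0$, and Lemma 4.2 gives $f(z)\approx f_*$.

Every other sector is obtained from a Dobrushin sector by switching one spoke, so (b) gives $f\approx f_*$ there too. Therefore
$$\operatorname{Var}_\Pi f\le\mathbb E_\Pi(f-f_*)^2\le\operatorname{poly}(N,T)\,\eta^2,$$
and (5) completes the proof. ∎

## 5 FPRAS

We anneal the gate weights. Put $\theta_0=1/\lceil\lambda T\rceil$ and $\theta_{j+1}=\min\{1,(1+1/T)\theta_j\}$. This sequence reaches $1$ after $O(T\log(2T))$ steps. *Tier $j$* is the circuit with gate weights $\theta_jx_s$. Theorem 4.1 holds in every tier with the same $C$.

From one tier to the next, every weight $w(z)$ grows by a factor in $[1,e]$. In tier $0$ we take $\hat Z_{t,\tau}=\lambda^{\ell(t,\tau,\mathbf 0)}$. These values are accurate, because $1\le Z_{t,\tau}/\hat Z_{t,\tau}\le(1+\lambda\theta_0)^T\le e$.

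**Lemma 5.1.** *Given accurate values $\hat Z$ for tiers $0,\dots,m$, with distributions $\Pi_0,\dots,\Pi_m$, we can sample from $\Pi_m$ within total variation distance $\zeta$ in time polynomial in the size of the circuit and $\log(1/\zeta)$.*

*Proof.* We follow the replication argument of [OAI26].

*Updates in tier $0$.* Choose a sector $(t,\tau)$ uniformly, and draw independent bits $X_1,\dots,X_T$ with odds $\lambda\theta_0x_s:1$. Reject unless all bits after $t$ are zero. Otherwise accept with probability
$$\lambda^{\ell(t,\tau,X)-\ell(t,\tau,\mathbf 0)-|X|}\le1 .$$
An accepted state has law $\Pi_0$, and acceptance has probability at least $1/e$. Replacing the current state upon acceptance is a reversible update whose Dirichlet form is at least $\operatorname{Var}_{\Pi_0}/e$.

*Updates between tiers.* The ratio $\Pi_{j-1}/\Pi_j$ lies in $[1/b,b]$, where $b=eB^4$. Use a step of the pair chain of tier $j$ as a Metropolis proposal for $\Pi_j\otimes\Pi_{j-1}$. The resulting Dirichlet form $\mathcal E'$ is at least $\mathcal E/b$. Hence
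$$\operatorname{Var}_{\Pi_j}f\le bC\,\mathcal E'(f\oplus g)\quad\text{for all }f,g.\tag{9}$$

*The product chain.* Take $R=\lceil8bC\rceil$ independent copies of each of $\Pi_0,\dots,\Pi_m$, listed as $Y_1,Y_2,\dots$ in increasing order of tier. The chain chooses one update uniformly from the following list:

- a tier-$0$ update of a copy $i$ in tier $0$;
- an update of a pair $(i,k)$, with $i$ in a tier $j\ge1$ and $k$ in tier $j-1$.

Write $\mathcal E_i$ and $\mathcal E_{ik}$ for the Dirichlet forms of these updates on the product space.

Let $F=\sum_SF_S$ be the orthogonal Hoeffding decomposition of a function of all the copies. Put $G_i=\sum_{\min S=i}F_S$, so that $\operatorname{Var}F=\sum_i\|G_i\|_2^2$. For $i$ in tier $0$ we have $\|G_i\|_2^2\le e\,\mathcal E_i(F)$.

For a pair $(i,k)$, let $H_{ik}$ be the sum of those $F_S$ for which the two smallest elements of $S$ are $k$ and $i$. Given $Y_{>i}$, the function $\mathbb E[F\mid Y_k,Y_{\ge i}]-H_{ik}$ is $G_i$ plus a function of $Y_k$ alone, and $G_i$ has mean zero. Averaging over other coordinates does not increase $\mathcal E_{ik}$. Also $\mathcal E_{ik}(H_{ik})\le2\|H_{ik}\|_2^2$. So (9) gives
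$$\|G_i\|_2^2\le bC\,\big(2\,\mathcal E_{ik}(F)+4\|H_{ik}\|_2^2\big).$$
Average over the $R$ choices of $k$, and sum over $i$. The $H_{ik}$ involve disjoint families of sets $S$, so $\sum\|H_{ik}\|_2^2\le\operatorname{Var}F$. We obtain
$$\operatorname{Var}F\le e\sum_i\mathcal E_i(F)+\tfrac14\sum_{(i,k)}\mathcal E_{ik}(F)+\tfrac12\operatorname{Var}F .$$
There are polynomially many updates, so the product chain has an inverse-polynomial spectral gap.

Start every copy at a state of time $0$. This starting point has probability at least $(B^2|\mathcal S|)^{-R(m+1)}$. Run the lazy chain, and output a copy from tier $m$. ∎

*Proof of Theorem 1.1.* Fix a sector $\sigma_0$ of time $0$. It has a single state, so $Z_{\sigma_0}$ is known. In any tier,
$$Z_\sigma=Z_{\sigma_0}\cdot\frac{\hat Z_\sigma}{\hat Z_{\sigma_0}}\cdot\frac{\Pi(\sigma)}{\Pi(\sigma_0)} .$$
Suppose tiers $0,\dots,m$ have accurate values. Every sector has inverse-polynomial mass. So polynomially many independent samples from Lemma 5.1 estimate all the $Z_\sigma$ of tier $m$ within a factor $2$, with any desired inverse-polynomial failure probability. Since $2e<B$, these estimates are accurate values for tier $m+1$.

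We proceed in this way to the last tier. There we estimate $Z_{T,\tau_0}$ within a factor $1\pm\varepsilon/3$, noting that $\tau_0=\delta(\text{white},\emptyset)$. A union bound over the tiers makes the total failure probability less than $1/5$. All running times are fixed in advance, and the algorithm aborts if an observed frequency is zero.

The estimates are rounded to polynomially many bits. All transition probabilities then lie in $\mathbb Q(\sqrt q)$ and have polynomial bit length, so they can be simulated with exponentially small error. The reduction in the Appendix completes the proof. ∎

## 6 Open problems

Our proof does not cover non-integer rational $q$ between $1$ and $4$. The only missing ingredient is Theorem 3.1, because the sequence $\psi$ changes sign there. The proof also does not cover the antiferroelectric six-vertex model with arrow reversal symmetry on planar graphs, whose weights differ from the Baxter–Kelland–Wu weights by external fields. Finally, our running time is a polynomial of large degree, and a practical algorithm would be of interest.

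## References

[ABF84] G. Andrews, R. Baxter, P. Forrester. Eight-vertex SOS model and generalized Rogers–Ramanujan-type identities. *J. Stat. Phys.* 35, 1984.

[AD78] R. Ahlswede, D. Daykin. An inequality for the weights of two families of sets, their unions and intersections. *Z. Wahrsch. Verw. Gebiete* 43, 1978.

[AFW95] N. Alon, A. Frieze, D. Welsh. Polynomial time randomized approximation schemes for Tutte–Gröthendieck invariants: the dense case. *Random Struct. Algorithms* 6, 1995.

[ALOV19] N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant. Log-concave polynomials II. STOC 2019.

[BCHPT20] C. Borgs, J. Chayes, T. Helmuth, W. Perkins, P. Tetali. Efficient sampling and counting algorithms for the Potts model on $\mathbb Z^d$ at all temperatures. STOC 2020.

[BKW76] R. Baxter, S. Kelland, F. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. *J. Phys. A* 9, 1976.

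[CL26] X. Chen, K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724.

[CLL19] J.-Y. Cai, T. Liu, P. Lu. Approximability of the six-vertex model. SODA 2019. arXiv:1712.05880.

[DGHMT21] H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. *Ann. Sci. ÉNS* 54, 2021.

[FK72] C. Fortuin, P. Kasteleyn. On the random-cluster model I. *Physica* 57, 1972.

[GJ12a] L. A. Goldberg, M. Jerrum. Approximating the partition function of the ferromagnetic Potts model. *J. ACM* 59, 2012.

[GJ12b] L. A. Goldberg, M. Jerrum. Inapproximability of the Tutte polynomial of a planar graph. *Comput. Complexity* 21, 2012.

[GL18] R. Gheissari, E. Lubetzky. Mixing times of critical two-dimensional Potts models. *Comm. Pure Appl. Math.* 71, 2018.

[JS93] M. Jerrum, A. Sinclair. Polynomial-time approximation algorithms for the Ising model. *SIAM J. Comput.* 22, 1993.

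[JSV04] M. Jerrum, A. Sinclair, E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM* 51, 2004.

[LM26] C. Liu, B. Meng. A simplified proof of the FPRAS for counting perfect matchings. arXiv:2610.26803.

[LY26] J. Liu, Y. Yin. Approximating #BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.

[OAI26] OpenAI. A fully polynomial randomized approximation scheme for perfect matchings in general graphs. Preprint, github.com/openai/math, 2026.

[Pas87] V. Pasquier. Two-dimensional critical systems labelled by Dynkin diagrams. *Nucl. Phys. B* 285, 1987.

[She05] S. Sheffield. Random surfaces. *Astérisque* 304, 2005.

[TT86] R. Tamassia, I. Tollis. A unified approach to visibility representations of planar graphs. *Discrete Comput. Geom.* 1, 1986.

[vdB93] J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. *Comm. Math. Phys.* 152, 1993.

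[Ver05] D. Vertigan. The computational complexity of Tutte invariants for planar graphs. *SIAM J. Comput.* 35, 2005.

[Wel93] D. Welsh. *Complexity: Knots, Colourings and Counting.* Cambridge University Press, 1993.

## Appendix

We reduce $Z(G;q,v)$ to the partition function of a circuit. Self-loops contribute factors $1+v_e$ and parallel edges can be merged, so assume that $G$ is simple.

Every planar graph is a minor of a rectangular grid $H$ of polynomial size. Such a minor can be found in polynomial time, for example from a visibility representation [TT86]. Thus $G$ arises from $H$ by deleting edges, contracting a forest, and discarding isolated vertices.

Let $H$ have $r\ge2$ vertices in each row, and place them in the black columns of $N=2r$ wires. Read $H$ row by row. A horizontal edge becomes a gate in a white column, and the edge is present when the gate is in state $1$. A vertical edge becomes a gate in a black column, and the edge is present when the gate is in state $0$. With top pattern $\tau_0$, Euler's formula gives
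$$q^{k(A)}=\lambda^{|V(H)|-|A|+\ell}\qquad\text{for }A\subseteq E(H).$$
So $Z(G;q,v)$ is an explicit factor times the partition function of this circuit. The gate of an edge $e$ of $G$ has weight $v_e/\lambda$ if it is horizontal and $\lambda/v_e$ if it is vertical. The gates of deleted and contracted edges are frozen in one state.

A gate frozen in state $0$ can be omitted. Replace each gate frozen in state $1$ by a free gate of weight $x=\lceil10\lambda|E(H)|/\varepsilon\rceil$, and divide the partition function by $x$. Each replacement multiplies the result by a factor in $[1,1+\lambda/x]$. The total factor is at most $e^{\varepsilon/10}$.

Finally, two consecutive gates in one column with weights $x'$ and $x''$ act as one gate of weight $x$, where
$$1+\lambda x=(1+\lambda x')(1+\lambda x'').$$
Hence a gate of any weight $x>0$ can be replaced by $O(\log(2+x))$ gates with weights in $(0,1]\cap\mathbb Q(\sqrt q)$. The resulting circuit has size polynomial in the input length and $\log(1/\varepsilon)$.
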